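\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{de}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\pts}{\mathsf{P}}
\DeclareMathOperator{\cosec}{cosec}
\DeclareMathOperator{\bend}{bend}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\title{Polyhedral approximation under cosectional curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the notion of protection from Delaunay triangulations to overlays of weighted Voronoi diagrams, and obtain triangulations adapted to several Riemannian metrics at once. With these we prove Petrunin's conjecture on global polyhedral approximation: a complete Riemannian manifold whose cosectional curvature is greater than $\kappa$ (less than $\kappa$) is a Lipschitz limit of polyhedral manifolds with Alexandrov curvature at least $\kappa$ (at most $\kappa$). In particular, as Gromov suggested, manifolds of sufficiently pinched negative curvature carry nonpositively curved piecewise Euclidean metrics.
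\end{abstract}

\tableofcontents

\section{Introduction}

A Riemannian manifold can be approximated by a polyhedral one: take a fine triangulation with well-shaped simplices, and replace each simplex by a simplex of constant curvature $\kappa$ with the same edge lengths. The remaining curvature is then concentrated in the angle defects around the faces of codimension two. Suitable averages of these defects converge to smooth curvatures~\cite{CMS84}, but this says nothing about the sign of an individual defect. A single defect of the wrong sign destroys a curvature bound in the sense of Alexandrov.

Petrunin~\cite{Pet03,Pet22} asked which manifolds can be approximated, in the Lipschitz sense, without losing such a bound. Near a face of codimension two a polyhedron resembles the product of a two-dimensional cone with a Euclidean space. This led him to the convex cone generated by the rotations of the curvature tensor of $\Sph^2\times\R^{m-2}$, and to the corresponding bounds on \emph{cosectional curvature}. He states that such a bound is necessary, shows that a strict bound suffices locally, and conjectures that it also suffices globally.

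The known global results need topological hypotheses. For lower bounds, Petrunin proves the conjecture when a finite cover of the manifold has stably trivial tangent bundle. He leaves open whether $\CP^2$ can be approximated by polyhedra of curvature at least $-\epsilon$. For upper bounds, he treats manifolds diffeomorphic to products of hyperbolic manifolds. Earlier, Charney, Davis and Moussong~\cite{CDM97} had put nonpositively curved piecewise Euclidean metrics on hyperbolic manifolds, and Gromov suggested that this should extend to sufficiently pinched negative curvature (see \cite[\S1.2]{DOZ99}). These constructions use convex hypersurfaces in an ambient space, and the hypotheses serve to provide that space and a framing of the normal bundle.

We prove the conjecture for both kinds of bound, with no topological hypothesis. If a complete Riemannian manifold has cosectional curvature greater than $\kappa$ at every point, then for every $\epsilon>0$ it is $(1+\epsilon)$-bi-Lipschitz to a $\kappa$-polyhedral manifold of curvature at least $\kappa$, and the same is true with the curvature inequalities reversed (Theorem~\ref{thm:main}). This answers the question about $\CP^2$, and confirms Gromov's suggestion with pinching constant $1+2/m^2$ in dimension $m$.

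Our main tool is the idea of \emph{protection}, due to Boissonnat, Dyer and Ghosh~\cite{BDG13}. They showed that if a point set is a definite distance from having too many points on an empty sphere, then its Delaunay simplices are thick, and its Delaunay triangulation survives a perturbation of the metric. We protect several weighted Voronoi diagrams \emph{jointly}, each in its own metric. The outcome is one triangulation which, at small scale, is a weighted Delaunay triangulation for each of finitely many prescribed metrics. Following Petrunin, we write the curvature tensor as a sum of Gauss-equation terms of positive definite forms, and we take these forms as the prescribed metrics. An intrinsic formula for the edge lengths then replaces the ambient space.

Several other ingredients have precedents. Weights were used to improve Delaunay simplices by Cheng et al.~\cite{CDE00}, and protection was used to triangulate manifolds in~\cite{BDG18}. The Lov\'asz local lemma was applied to Delaunay triangulations in~\cite{BDG15}, and in combination with a compactness argument by Fr\k{a}czyk and Lowe~\cite{FL24}.

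Section~\ref{sec:background} collects the facts we need about curvature. In Section~\ref{sec:protection} we define joint protection, show that it can be achieved, and derive thickness and convexity from it in Euclidean space. Section~\ref{sec:stability} transfers these properties to the manifold. In Section~\ref{sec:curvature} we choose the edge lengths and verify the curvature bounds. For upper bounds this requires excluding short closed geodesics from links of every dimension.

\section{Background}
\label{sec:background}

Throughout, $(M,g)$ is a smooth, connected, complete Riemannian manifold without boundary, of dimension $m\ge2$, with distance function $d$.

\subsection{Cosectional curvature}

We identify an algebraic curvature tensor with its biquadratic form. Thus the curvature tensor of $g$ is $R(u,v)=\sec(u,v)\,|u\wedge v|^2$. We will use the standard expansion, locally uniform in $x$,
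\begin{equation}
\label{eq:expansion}
 d(\exp_xu,\exp_xv)^2=|u-v|^2-\tfrac13R(u,v)+O\big((|u|+|v|)^5\big).
\end{equation}
A symmetric bilinear form $A$ defines the curvature tensor
\[
 (A\wedge A)(u,v)=A(u,u)A(v,v)-A(u,v)^2 .
\]
In each tangent space, let $\cone$ be the convex cone of finite sums of tensors $(\alpha\wedge\beta)^2$, where $\alpha$ and $\beta$ are covectors.

\begin{de}[Cosectional curvature]
We write $\cosec\ge\kappa$ if $R-\kappa\,g\wedge g\in\cone$ at every point, and $\cosec\le\kappa$ if $\kappa\,g\wedge g-R\in\cone$ at every point. Strict inequality means that the tensor lies in the interior of $\cone$ at every point.
\end{de}

For $m\le3$ these are bounds on sectional curvature, and for $m=4$ they are bounds on the curvature operator \cite[\S1.E]{Pet22}. The next lemma shows that $g\wedge g$ is interior to $\cone$. Hence $\cosec\ge\kappa$ implies $\cosec>\kappa'$ for $\kappa'<\kappa$, and similarly for upper bounds.

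\begin{lem}[Pinching]
\label{lem:pinching}
If a curvature tensor $E$ has all its sectional curvatures in $[-1,1]$, then $(m-1)^2\,g\wedge g+E\in\cone$.
\end{lem}
\begin{proof}
In orthonormal coordinates put $w_{ij}=dx_i\wedge dx_j$, so that $g\wedge g=\sum_{i<j}w_{ij}^2$. Expand $E$ as a quadratic form in the $w_{ij}$ using its components. By Berger's inequalities~\cite{Ber60}, for distinct $i,j,k,l$ the coefficients of $w_{ij}^2$, $2w_{ij}w_{ik}$ and $2w_{ij}w_{kl}$ have absolute value at most $1$, $1$ and $4/3$, respectively.

A term of the first kind lies in $\cone$ after adding $w_{ij}^2$. A term of the second kind does so after adding $w_{ij}^2+w_{ik}^2$, since $w_{ij}\pm w_{ik}$ is decomposable.

For the third kind, fix $e=\pm1$. Averaging $((dx_i+a\,dx_k)\wedge(dx_j+ae\,dx_l))^2$ over $a=\pm1$ gives $(w_{ij}+ew_{kl})^2+(w_{il}+ew_{kj})^2\in\cone$. Add the same expression with $i,j$ exchanged and $e$ replaced by $-e$. The Pl\"ucker relation yields
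\[
 Q+w_{ij}^2+w_{kl}^2+6e\,w_{ij}w_{kl}\in\cone,
\]
where $Q$ is the sum of the six squares with indices in $\{i,j,k,l\}$. So the three terms of the third kind with these indices are absorbed by $\frac49\cdot4Q$. In total, each $w_{ij}^2$ has been added with coefficient $1+2(m-2)+\frac89(m-2)(m-3)\le(m-1)^2$.
\end{proof}

The pointwise form of the following decomposition appears in \cite[\S1.E]{Pet22}.

\begin{lem}[Decomposition]
\label{lem:decomposition}
If $S$ is a smooth field of curvature tensors on $M$ lying in the interior of $\cone$, then there are finitely many smooth Riemannian metrics $A_1,\dots,A_q$ on $M$ with $S=\sum_iA_i\wedge A_i$.
\end{lem}
\begin{proof}
Fix $x\in M$, and let $r$ be the dimension of the space of curvature tensors at $x$. We have $(\alpha\wedge\beta)^2=A\wedge A$ for the semidefinite form $A=\alpha^2+\beta^2$. Therefore the convex cone generated by the $A\wedge A$ with $A$ positive definite has closure containing $\cone$, and so it contains the interior of $\cone$.

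Write $S(x)$ as the sum of a basis of $r$ tensors in that interior. By Carath\'eodory's theorem each of them is a sum of $r$ tensors $A\wedge A$ with $A$ positive definite. Extend these $r^2$ forms to metrics near $x$. On a neighbourhood of $x$, the tensor $S$ is interior to the cone generated by their tensors $A\wedge A$.

This cover of $M$ has a locally finite refinement consisting of $m+1$ families of pairwise disjoint open sets. Shrink it to a closed cover, and in each family interpolate between the local metrics and $g$ outside the closed sets. We obtain $q=(m+1)r^2$ metrics $\tilde A_i$ on $M$ such that $S$ is everywhere interior to the cone generated by the $\tilde A_i\wedge\tilde A_i$.

At each point the linear map $(c_i)\mapsto\sum c_i\tilde A_i\wedge\tilde A_i$ is then surjective, and $S$ has a preimage with all $c_i>0$. By surjectivity this preimage extends to a smooth positive local solution. A partition of unity gives a global one, and we put $A_i=\sqrt{c_i}\,\tilde A_i$.
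\end{proof}

\subsection{Polyhedral manifolds}

A \emph{$\kappa$-polyhedral manifold} is a locally finite combinatorial manifold whose simplices are geodesic simplices of the model space of curvature $\kappa$, glued isometrically, with the resulting length metric. The \emph{link} of a simplex $\tau$ is the piecewise spherical complex of unit vectors normal to $\tau$. If $\tau$ has codimension two, its link is a circle, whose length is the \emph{total angle} at $\tau$. We use two standard criteria for a complete $\kappa$-polyhedral manifold $X$.
\begin{enumerate}
\item[(L)] If every total angle is at most $2\pi$, then $X$ has curvature at least $\kappa$ in the sense of Alexandrov \cite{BGP92,AKP24}.
\item[(U)] If no link of a simplex contains an isometrically embedded circle of length less than $2\pi$, then $X$ has curvature at most $\kappa$, that is, it is locally $\mathrm{CAT}(\kappa)$.
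\end{enumerate}
Criterion (U) is Gromov's link condition applied inductively \cite[II.5.2 and II.5.4]{BH99}. We call $M$ a \emph{Lipschitz limit} of a class of spaces if, for every $\epsilon>0$, it is $(1+\epsilon)$-bi-Lipschitz homeomorphic to a member of the class.

Suppose a function $f$ is affine on each simplex of a triangulation of $\R^m$. Let $[b_0,\dots,b_m]$ be an $m$-simplex, and let $b'=\sum\lambda_jb_j$, with $\sum\lambda_j=1$, be the new vertex of an $m$-simplex sharing a facet with it. The \emph{bend} of $f$ at this pair is
\[
 \bend(f)=f(b')-\sum_j\lambda_jf(b_j).
\]
The function is convex exactly when all its bends are nonnegative. It is \emph{strictly convex on the triangulation} if they are all positive. We use the same language for simplicial fans.

\subsection{Sizing functions}

Since $M$ need not be compact, the scale of our triangulations must vary. A \emph{sizing function} is a positive locally Lipschitz function $h$ on $M$. We write $|\nabla h|$ for its pointwise Lipschitz constant. A statement holds for \emph{sufficiently fine} $h$ if there is a positive continuous function $\epsilon_0$ on $M$ such that it holds whenever $h+|\nabla h|\le\epsilon_0$. Such $h$ always exist: take
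\[
 h(x)=\tfrac12\inf_y\big(\epsilon_0(y)+d_0(x,y)\big),
\]
where $d_0$ is the distance of the metric $\epsilon_0^2g$. When $M$ is compact, $h$ may be taken to be a small constant.

\section{Joint protection}
\label{sec:protection}

In this section we fix Riemannian metrics $B_1,\dots,B_q$ on $M$, with distances $d_1,\dots,d_q$, and a continuous function $\Lambda\ge1$ with $\Lambda^{-2}g\le B_i\le\Lambda^2g$. We construct a weighted Voronoi diagram for each metric so that their overlay is far from degenerate. We then study what this implies when the metrics are constant.

\subsection{Sites and slack}

Let $h$ be fine enough to be $\frac1{10}$-Lipschitz for every $d_i$. Choose a maximal set $\pts_i\subset M$ such that $d_i(p,p')\ge\min\{h(p),h(p')\}$ for distinct $p,p'\in\pts_i$. It is locally finite, and every $y\in M$ has $d_i(y,\pts_i)<h(y)$. The elements of the disjoint union of the $\pts_i$ are \emph{sites}, and those of $\pts_i$ have \emph{colour} $i$. A set of sites is \emph{colourful} if every colour occurs in it.

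Give each site a weight $w_p\in[0,h(p)^2]$. For $p\in\pts_i$ define
\[
 \pi_p(y)=d_i(y,p)^2+w_p,\qquad \mu_i=\min_{p\in\pts_i}\pi_p,\qquad s_p=\pi_p-\mu_i .
\]
We call $s_p$ the \emph{slack} of $p$. It vanishes exactly on the weighted Voronoi cell of $p$. For a colourful set $\sigma$, put
\[
 V(\sigma)=\{y: s_p(y)=0\text{ for all }p\in\sigma\}.
\]
Since $\mu_i<3h^2$, we have
\begin{equation}
\label{eq:local}
 s_p(y)\le h(y)^2\quad\Longrightarrow\quad d_i(y,p)<2h(y)\quad\Longrightarrow\quad \tfrac45h(y)\le h(p)\le\tfrac65h(y).
\end{equation}

\subsection{Protected weights}

At any point at least $q$ sites have zero slack, and each further one imposes an equation. Generically there are thus at most $m+q$. We ask for this to hold with a margin.

\begin{de}[Joint protection]
Let $\delta:M\to(0,1]$ be continuous. The weighted sites are \emph{jointly $\delta$-protected} if, at every $y\in M$, at most $m+q$ sites satisfy $s_p(y)<\delta(y)h(y)^2$.
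\end{de}

For $q=1$ this is a weighted form of the protection of~\cite{BDG13}. It is essential that the margin can be chosen independently of the scale.

\begin{lem}[Existence of protected weights]
\label{lem:weights}
There is a continuous $\delta:M\to(0,1]$ such that, for every sufficiently fine $h$, the sites admit jointly $\delta$-protected weights.
\end{lem}
\begin{proof}
Put $\delta=(2\Lambda)^{-N}$, where $N=N(m,q)$ will be chosen below. When working near a point $x$, we write $C$ for powers of $2\Lambda(x)$ whose exponents depend only on $m$ and $q$, and not on $N$.

Call a colourful set $\sigma$ of $m+q+1$ sites a \emph{candidate} if the set
\[
 U_\sigma=\{y: d_i(y,p)<2h(y)\text{ for all $i$ and all }p\in\sigma\cap\pts_i\}
\]
is nonempty. Choose the weights independently and uniformly in their intervals. Let $E_\sigma$ be the event that, for some $y\in U_\sigma$, we have $|\pi_p(y)-\pi_{p'}(y)|<\delta(y)h(y)^2$ for all $p,p'\in\sigma$ of equal colour. This event depends only on the weights in $\sigma$. By~\eqref{eq:local}, if no $E_\sigma$ occurs then the sites are jointly $\delta$-protected.

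Fix a candidate $\sigma$ and $x\in U_\sigma$, and let $D$ be the $g$-ball of radius $20\Lambda(x)h(x)$ about $x$. For sufficiently fine $h$ the following hold on $D$: the functions $h,\delta,\Lambda$ are within a factor $2$ of their values at $x$, normal coordinates are $2$-bi-Lipschitz, and $B_i$-lengths and distances are within a factor $2\Lambda(x)$ of those of $g$. By~\eqref{eq:local}, if a candidate $\sigma'$ meets $\sigma$, then $D$ contains $U_{\sigma'}$ and the sites of $\sigma'$. By packing, $D$ contains at most $C$ sites, so at most $C$ candidates meet $\sigma$.

Select a site $p_i\in\sigma$ of each colour and condition on the weights of these $q$ sites. Define $Z:D\to\R^{m+1}$, with one coordinate for each remaining site $p\in\sigma\cap\pts_i$, by
\[
 Z(y)_p=\pi_{p_i}(y)-d_i(y,p)^2 .
\]
This map is $Ch(x)$-Lipschitz. If $E_\sigma$ occurs, then the vector of the remaining $m+1$ weights is within $C\delta(x)h(x)^2$ of $Z(D)$. We can cover $D$ by $C\delta(x)^{-m}$ sets of diameter $\delta(x)h(x)$. The weight vector therefore lies in a union of $C\delta(x)^{-m}$ cubes of side $C\delta(x)h(x)^2$, and so $\Pr(E_\sigma)\le C\delta(x)$.

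It follows that
\[
 \sum_{\sigma'\cap\sigma\ne\emptyset}\Pr(E_{\sigma'})\le C\delta(x)\le\tfrac14
\]
once $N$ is large enough. Under this condition the Lov\'asz local lemma (\cite[Lemma 5.1.1]{AS16}, with parameters $2\Pr(E_\sigma)$) shows that any finitely many of the events can be avoided simultaneously. The events are open subsets of a compact product of intervals, so all of them can be avoided.
\end{proof}

\subsection{Thickness from joint protection}

We now consider the Euclidean model of this situation. A \emph{flat configuration} with constants $\Lambda\ge1$ and $0<\delta\le1$ consists of constant forms $B_i$ on $\R^m$, with eigenvalues in $[\Lambda^{-2},\Lambda^2]$, and coloured sites with weights in $[0,1]$, such that:
\begin{enumerate}
\item[(F1)] in the metric $B_i$, the sites of colour $i$ are at distance at least $1$ from each other, and every point is within distance $1$ of one of them;
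\item[(F2)] at every point, at most $m+q$ sites have slack less than $\delta$.
\end{enumerate}
Until the end of this section, $c$ and $C$ denote positive constants depending only on $m,q,\Lambda,\delta$.

The function
\[
 F_i(y)=B_i(y,y)-\mu_i(y)=\max_{p\in\pts_i}\big(2B_i(p,y)-B_i(p,p)-w_p\big)
\]
is convex and piecewise affine. The nonempty sets $V(\sigma)$ are the cells of the common refinement of the polyhedral subdivisions defined by $F_1,\dots,F_q$. We call this refinement the \emph{overlay}. Each cell $V(\sigma)$ lies within distance $2\Lambda$ of each site of $\sigma$, and all the functions $F_i$ and $s_p$ are affine on it.

\begin{lem}[Cells of the overlay]
\label{lem:cells}
In a flat configuration, if $\sigma$ is colourful and $V(\sigma)\neq\emptyset$, then $\dim V(\sigma)=m+q-|\sigma|$, and $\sigma$ is exactly the set of sites whose slack vanishes on $V(\sigma)$.

If $V(\sigma)$ is a vertex $v$, then $s_p(v)\ge\delta$ for all $p\notin\sigma$. Moreover, if we select $p_i\in\sigma\cap\pts_i$, then the $m$ functions $\pi_p-\pi_{p_i}$, for $p\in\sigma\cap\pts_i\setminus\{p_i\}$ and $1\le i\le q$, are affine coordinates centred at $v$.
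\end{lem}
\begin{proof}
Let $v$ be a vertex of a cell, and let $\sigma$ consist of all sites with zero slack at $v$. Near $v$, the set $V(\sigma)$ is the affine subspace defined by the $|\sigma|-q$ equations $\pi_p=\pi_{p_i}$. Since $v$ is an extreme point, this subspace is $\{v\}$, and so $|\sigma|\ge m+q$. By (F2) equality holds, the equations are independent, and all other slacks at $v$ are at least $\delta$.

The differences $\pi_p-\pi_{p_i}$ can now be prescribed freely near $v$. Hence every colourful $\sigma'\subset\sigma$ is the exact set of sites with zero slack at some point near $v$, and $V(\sigma')$ has codimension $|\sigma'|-q$. Every cell has a vertex, so this covers all cells.
\end{proof}

Let $b_\sigma$ be the average of the vertices of $V(\sigma)$. By packing, a cell has at most $C$ vertices. If $p\notin\sigma$, then $s_p\ge\delta$ at one of them at least. Thus
\begin{equation}
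\label{eq:gap}
 s_p(b_\sigma)=0\quad\text{if }p\in\sigma,\qquad s_p(b_\sigma)\ge c\quad\text{if }p\notin\sigma .
\end{equation}
Let $T_\infty$ be the barycentric subdivision of the overlay, with vertices $b_\sigma$. Its $m$-simplices $[b_0,\dots,b_m]$ correspond to chains $\sigma_0\supset\dots\supset\sigma_m$, where $\dim V(\sigma_k)=k$ and $b_k=b_{\sigma_k}$.

\begin{lem}[Thickness from joint protection]
\label{lem:thick}
Every $m$-simplex of $T_\infty$ has diameter at most $C$ and altitudes at least $c$.
\end{lem}
\begin{proof}
The diameter is at most $4\Lambda$. Write $\sigma_{k-1}=\sigma_k\cup\{p\}$, and let $p'\in\sigma_m$ have the colour of $p$. The affine function $\pi_p-\pi_{p'}$ has gradient at most $C$, since both sites are within $2\Lambda$ of $b_0$. It equals $s_p$ on the simplex. By~\eqref{eq:gap} it vanishes at $b_0,\dots,b_{k-1}$ and is at least $c$ at $b_k$. So $b_k$ is at distance at least $c$ from the affine hull of its predecessors. The volume is therefore at least $c$, and this bounds the altitudes from below.
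\end{proof}

\subsection{Convexity from thickness}

The functions $F_i$ do not bend inside the cells of the overlay. A classical way to obtain strict convexity on a barycentric subdivision is to lower the barycentres by amounts that depend sharply on dimension. Thickness makes these amounts uniform. For $0<\eta<1$, let $\psi_\eta$ be affine on the simplices of $T_\infty$, with
\[
 \psi_\eta(b_\sigma)=-\eta^{|\sigma|-q+1}=-\eta^{m+1-\dim V(\sigma)} .
\]

\begin{lem}[Strict convexity]
\label{lem:convex}
For every $\nu>0$ there is $\eta_0=\eta_0(m,q,\Lambda,\delta,\nu)>0$ such that, if $0<\eta\le\eta_0$ and $c_1,\dots,c_q\ge\nu$, then $\sum_ic_iF_i+\psi_\eta$ is strictly convex on $T_\infty$.
\end{lem}
\begin{proof}
An $m$-simplex adjacent to $[b_0,\dots,b_m]$ is obtained by replacing one member $\sigma_k$ of the chain by another set $\sigma'$. Write $b'=b_{\sigma'}=\sum\lambda_jb_j$. Lemma~\ref{lem:thick} gives $|\lambda_j|\le C$. Every $\bend(F_i)$ is nonnegative. Let $p$ be the unique site of $\sigma_k\setminus\sigma'$, and let $i$ be its colour.

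Suppose $k=m$. On $V(\sigma_m)$ we have $F_i(y)=B_i(y,y)-\pi_p(y)$, so $\bend(F_i)=s_p(b')\ge c$. Since $|\bend(\psi_\eta)|\le C\eta$, the total bend is at least $c\nu-C\eta$.

Suppose $k<m$. Then $b'\in V(\sigma_{k+1})$, so $\lambda_j=0$ for $j>k+1$. The slack $s_p$ is affine and at most $C$ on this cell, and it vanishes at $b_0,\dots,b_k$. Hence $\lambda_{k+1}=s_p(b')/s_p(b_{k+1})\ge c$, and
\[
 \bend(\psi_\eta)=-\eta^{m+1-k}+\sum_{j\le k+1}\lambda_j\eta^{m+1-j}\ge\eta^{m-k}(c-C\eta).
\]
In both cases the total bend is positive for small $\eta$.
\end{proof}

\section{Stability of the overlay}
\label{sec:stability}

At the scale $h$, the metrics $B_i$ are small perturbations of constant ones. We show that a jointly protected overlay keeps its combinatorics under such a perturbation, and so defines a triangulation of $M$. Throughout, $\delta$ and the weights are those of Lemma~\ref{lem:weights}.

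\subsection{The barycentric complex}

Fix a smooth proper embedding of $M$ in a Euclidean space, and a smooth retraction $\varrho$ of a neighbourhood onto $M$. We use them only to define the \emph{average} of nearby points $y_j\in M$, with barycentric coefficients $\lambda_j$, as $\varrho(\sum\lambda_jy_j)$.

Call a colourful set $\sigma$ \emph{full} if $|\sigma|=m+q$ and $V(\sigma)\ne\emptyset$, and choose a point $v_\sigma\in V(\sigma)$ for each full set. Let $T$ be the abstract simplicial complex whose vertices are the colourful subsets of full sets, and whose simplices are the chains under inclusion. For a vertex $\sigma$, let $b_\sigma\in M$ be the equally weighted average of the $v_{\sigma'}$ over all full $\sigma'\supset\sigma$. Define
\[
 \Phi:|T|\to M
\]
by sending $\sigma$ to $b_\sigma$ and extending over each simplex by averages. For a flat configuration, with linear averages, this construction gives $T_\infty$ and the identity map.

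Consider a chain, and a site $p\in\pts_i$ in its smallest member. By~\eqref{eq:local}, all the points $v_{\sigma'}$ involved in that chain are within $d_i$-distance $\frac52h(p)$ of $p$. In normal coordinates for $B_i$ at $p$, their averages differ from linear averages by $O(h(p)^2)$, locally uniformly in $p$. So for sufficiently fine $h$ the map $\Phi$ is defined, and
\begin{equation}
\label{eq:small}
 d_i(y,p)\le3h(p)\quad\text{for every $y$ in the image of the chain.}
\end{equation}
From now on all sizing functions are assumed to be at least this fine.

\subsection{Blow-ups}

A \emph{blow-up} at $x\in M$ consists of points $x_n\to x$ and sizing functions $h_n$, each with its choices of sites, protected weights and points $v_\sigma$, such that $h_n+|\nabla h_n|\to0$ uniformly on the closed unit ball about $x$. We write $T_n$ and $\Phi_n$ for the resulting complexes and maps.

\begin{lem}[Blow-up principle]
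\label{lem:principle}
Consider an assertion about the construction and a point of $M$. Suppose every blow-up has a subsequence along which the assertion holds at $x_n$. Then for sufficiently fine $h$ it holds at every point.
\end{lem}
\begin{proof}
Each $x$ has a neighbourhood $U_x$ in its unit ball, and a number $\epsilon_x>0$, such that the assertion holds on $U_x$ whenever $h+|\nabla h|\le\epsilon_x$ on the closed unit ball. Otherwise there would be a blow-up at $x$ along which it always fails. Cover $M$ by sets $U_x$, with finitely many centres in each bounded set, and choose $\epsilon_0\le\epsilon_x$ on each of the corresponding balls.
\end{proof}

Given a blow-up, put $t_n=h_n(x_n)^2$. Choose orthonormal frames at $x_n$ converging to a frame at $x$, and use the coordinates $y\mapsto\exp_{x_n}(\sqrt{t_n}\,y)$, $y\in\R^m$. Uniformly on bounded sets, $g/t_n$ converges to the Euclidean metric, $B_i/t_n$ converges to the constant form $B_i(x)$, and $h_n^2/t_n\to1$. If points $y_{j,n}$ converge to $y_j$ in these coordinates, then their average converges in $C^1$, as a function of $(\lambda_j)$, to $\sum\lambda_jy_j$. This is because $d\varrho$ is the identity on $TM$.

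The sites of each colour are uniformly separated in these coordinates. After passing to a subsequence, they converge on bounded sets, together with the normalised weights $w_p/t_n$. We then call the blow-up \emph{convergent}, and we identify each limit site with the sites that approach it. By~\eqref{eq:local}, the functions $\pi_p/t_n$, $\mu_i/t_n$ and $s_p/t_n$ converge locally uniformly to those of the limit. The limit is a flat configuration with constants $\Lambda(x)$ and $\delta(x)$. In particular (F2) holds, since a violation would consist of finitely many strict inequalities and would persist for large $n$.

The next proof adapts the topological argument for perturbed circumcentres in~\cite{BDG13}, which is credited there to Cohen-Steiner.

\begin{lem}[Stability of the complex]
\label{lem:stable}
Along a convergent blow-up:
\begin{enumerate}
\item[(a)] every finite subcomplex of $T_\infty$ is a subcomplex of $T_n$ for large $n$, and $\Phi_n$ converges in $C^1$ to the identity on each of its simplices;
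\item[(b)] for every bounded $D\subset\R^m$, some finite subcomplex of $T_\infty$ contains, for large $n$, all simplices of $T_n$ whose images meet $D$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\sigma$ be a colourful set of $m+q$ limit sites. If $\sigma$ is full for infinitely many $n$, then the corresponding points $v_\sigma$ stay bounded, and their limit points lie in the limit cell $V(\sigma)$. So $\sigma$ is full in the limit, and the $v_\sigma$ converge to the single point $V(\sigma)$.

Conversely, suppose $V(\sigma)=\{v\}$ in the limit. Let $Z:\R^m\to\R^m$ be the affine coordinate map of Lemma~\ref{lem:cells}, and let $Z_n$ be given by the same differences at stage $n$, divided by $t_n$. Choose a closed ball about $v$ on which all sites outside $\sigma$ have limit slack at least $\delta/2$. For large $n$, the map
\[
 y\mapsto Z^{-1}\big(Z(y)-Z_n(y)\big)
\]
sends this ball into itself. By Brouwer's theorem it has a fixed point, which is a zero of $Z_n$. At that point the sites outside $\sigma$ have positive slack, and the sites of $\sigma$ of any one colour have equal slack, which must therefore be zero. So $\sigma$ is full for all large $n$.

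By \eqref{eq:local} and \eqref{eq:small}, each of (a) and (b) involves only the sites in a fixed bounded set. We apply the above to the finitely many subsets of these sites, and use the convergence of averages.
\end{proof}

\begin{lem}[Triangulation]
\label{lem:homeo}
For sufficiently fine $h$, the complex $T$ is a combinatorial manifold and $\Phi$ is a locally bi-Lipschitz homeomorphism.
\end{lem}
\begin{proof}
Take a convergent blow-up, and let $D\subset\R^m$ be the closed unit ball. By Lemma~\ref{lem:stable}, for large $n$ the set $\Phi_n^{-1}(D)$ lies in a fixed ball $D'\supset2D$ of $|T_\infty|=\R^m$, which we may regard as a subset of $|T_n|$. On $D'$, the map $\Phi_n-\mathrm{id}$ tends to zero uniformly, and so does its Lipschitz constant. Thus $\Phi_n$ is bi-Lipschitz on $D'$, and its image contains $D$ by the contraction principle. Hence $\Phi_n:\Phi_n^{-1}(D)\to D$ is a bi-Lipschitz homeomorphism. The stars of the vertices mapped to $D$ are stars of $T_\infty$. Now apply Lemma~\ref{lem:principle}.
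\end{proof}

\subsection{A common triangulation}

We now start from arbitrary Riemannian metrics $A_1,\dots,A_q$ and choose the $B_i$ to suit them. Let $\nu$ be a smooth positive function with $\nu\sum_jA_j\le\frac12A_i$ for all $i$. Then $q\nu\le\frac12$, the forms $B_i=A_i-\nu\sum_jA_j$ are Riemannian metrics, and
\[
 A_i=B_i+\frac{\nu}{1-q\nu}\sum_jB_j=\sum_jc_{ij}B_j,\qquad c_{ij}\ge\nu .
\]
Construct $T$ from these $B_i$, and identify its vertices with their images in $M$.

The hypotheses of Lemma~\ref{lem:convex} persist when $\Lambda$ is increased or $\delta,\nu$ are decreased. So one value of $\eta_0$ serves for the constants $\Lambda(x),\delta(x),\nu(x)$ at all $x$ in a compact set. We can therefore fix a positive continuous function $\eta$, independent of $h$, such that the lemma applies to $\eta(x)$ for every $x$. At each vertex define
\[
 \varphi_i(b_\sigma)=-\frac12\Big(\sum_jc_{ij}\mu_j+\eta^{|\sigma|-q+1}h^2\Big)(b_\sigma).
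\]
In a convergent blow-up, let $a_n$ be the vertex of $T_n$ corresponding to a vertex $a$ of $T_\infty$. Then $\varphi_i(a_n)/t_n$ has a limit $\hat\varphi_i(a)$, and with all coefficients evaluated at $x$,
\[
 \tfrac12A_i(a,a)+\hat\varphi_i(a)=\tfrac12\Big(\sum_jc_{ij}F_j+\psi_\eta\Big)(a).
\]
Lemmas \ref{lem:convex} and \ref{lem:homeo} now give the result of this section.

\begin{thm}[Common triangulation]
\label{thm:common}
Let $A_1,\dots,A_q$ be Riemannian metrics on $M$. For sufficiently fine $h$, the map $\Phi:|T|\to M$ is a triangulation. In every convergent blow-up, and for every $i$, the piecewise affine function $f_i$ with vertex values
\[
 f_i(a)=\tfrac12A_i(a,a)+\hat\varphi_i(a)
\]
is strictly convex on $T_\infty$.
\end{thm}

In other words, $T_\infty$ is a weighted Delaunay triangulation for each of the forms $A_i(x)$.

\section{Polyhedral curvature}
\label{sec:curvature}

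We will give $T$ a polyhedral metric whose tangent cones look, to first order, like graphs of convex functions. We study such cones first. In this section the upper sign in $\pm$ and $\mp$ corresponds to a lower curvature bound, and the lower sign to an upper curvature bound.

\subsection{Almost flat cones}

\begin{de}[Graph cones]
\label{de:cones}
Let $k\ge2$, and let $t_n\to0$ be positive. For each $n$, take a complete simplicial fan in $\R^k$ and a Euclidean metric $G_n$ on each of its cones, agreeing on common faces. These form a \emph{sequence of graph cones} if, uniformly over the cones,
\[
 G_n=|\cdot|^2\pm t_n\sum_{i=1}^q(df_{i,n})^2+o(t_n),
\]
where each $f_{i,n}$ is convex, is linear on the cones, and converges locally uniformly to the support function $f_i$ of a convex polytope $D_i$ with nonempty interior.
\end{de}

Let $L_n$ be the unit sphere of $G_n$, with its piecewise spherical length metric $\dist_n$. Radial projection identifies it with the round sphere $(\Sph^{k-1},\dist)$, and this identification is $(1+O(t_n))$-bi-Lipschitz. Shortest paths in $L_n$ consist of finitely many geodesic segments in simplices \cite[I.7]{BH99}, so they become finite unions of great-circle arcs. We only consider curves of this kind.

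Let $\gamma$ be parametrised by round arclength. Its speed in $L_n$ is
\[
 \frac{\sqrt{G_n(\gamma,\gamma)G_n(\gamma',\gamma')-G_n(\gamma,\gamma')^2}}{G_n(\gamma,\gamma)}
 =1\pm\frac{t_n}2\sum_i\big(df_{i,n}(\gamma')^2-f_{i,n}(\gamma)^2\big)+o(t_n).
\]
Its length in $L_n$ is therefore
\begin{equation}
\label{eq:length}
 \len_n\gamma=(1+o(t_n))\len\gamma\mp t_nI_n(\gamma),\qquad
 I_n(\gamma)=\frac12\sum_i\int\big((f_{i,n}\circ\gamma)^2-((f_{i,n}\circ\gamma)')^2\big).
\end{equation}
Define $I$ in the same way from the $f_i$. If $\Gamma$ is the great circle in a plane $\Pi$, then $f_i|_\Pi$ is the support function of the orthogonal projection $D_i|\Pi$. The classical formula for area in terms of the support function gives
\begin{equation}
\label{eq:area}
 I(\Gamma)=\sum_i\area(D_i|\Pi)>0 .
\end{equation}

\begin{lem}[Total angle]
\label{lem:angle}
If $k=2$, then $L_n$ has length $2\pi\mp t_n\sum_i\area(D_i)+o(t_n)$.
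\end{lem}
\begin{proof}
Apply~\eqref{eq:length} to the unit circle. By the area formula, $I_n$ is the sum of the areas of the convex sets with support functions $f_{i,n}$, and these sets converge to the $D_i$.
\end{proof}

\subsection{Short circles in links}

Now take the lower sign. By \eqref{eq:length} and \eqref{eq:area}, great circles gain length of order $t_n$. We must show that a closed geodesic cannot cancel this gain by deviating from a great circle.

\begin{lem}[First variation of distance]
\label{lem:distance}
Suppose $y_n\to y$ and $z_n\to z$ in $\Sph^{k-1}$, with $0<\dist(y,z)<\pi$, and let $\gamma$ be the shortest round arc from $y$ to $z$. Then
\[
 \dist_n(y_n,z_n)=\dist(y_n,z_n)+t_nI(\gamma)+o(t_n).
\]
\end{lem}
\begin{proof}
Let $\gamma_n$ be any curves from $y_n$ to $z_n$ with $\len\gamma_n\to\len\gamma$. We claim that $I_n(\gamma_n)\to I(\gamma)$. Parametrise all curves on $[0,1]$ with constant round speed. Since $\gamma$ is the unique shortest arc, $\gamma_n\to\gamma$ uniformly. The derivatives converge weakly in $L^2$ and their norms converge, so they converge strongly. It suffices to prove the claim along subsequences for which they converge almost everywhere.

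Fix a parameter at which the derivatives converge and at which all the curves, and their compositions with the convex functions, are differentiable. If $\zeta_n$ is any subgradient of $f_{i,n}$ at the corresponding point of $\gamma_n$, then $f_{i,n}\circ\gamma_n-\langle\zeta_n,\gamma_n\rangle$ has a minimum at that parameter. Thus $(f_{i,n}\circ\gamma_n)'=\langle\zeta_n,\gamma_n'\rangle$, and the same holds for $f_i$ and $\gamma$. The $\zeta_n$ are bounded, and their limit points are subgradients of $f_i$. Hence $(f_{i,n}\circ\gamma_n)'\to(f_i\circ\gamma)'$, and the claim follows by dominated convergence.

Now use~\eqref{eq:length}. Taking $\gamma_n$ to be the round arc gives the upper bound. Taking it to be a shortest path in $L_n$ gives the lower bound, because $\len\gamma_n\ge\dist(y_n,z_n)$.
\end{proof}

\begin{lem}[Almost geodesic polygons]
\label{lem:polygon}
If a closed geodesic polygon in $\Sph^{k-1}$ has length $L>0$ and its exterior angles sum to $\Theta$, then
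\[
 L+\Theta\ge2\pi\qquad\text{and}\qquad L^2\ge4\pi^2\big(1-\Theta^2/L^2\big).
\]
\end{lem}
\begin{proof}
The total curvature of the polygon in $\R^k$ is $L+\Theta$, so the first inequality is Fenchel's theorem. Let $\gamma$ be the arclength parametrisation. On each side $\gamma''=-\gamma$, so $\int\gamma$ is the sum of the jumps of $\gamma'$. The mean value $\bar\gamma$ thus satisfies $|\bar\gamma|\le\Theta/L$. Wirtinger's inequality gives
\[
 L(1-|\bar\gamma|^2)=\int|\gamma-\bar\gamma|^2\le\Big(\frac{L}{2\pi}\Big)^2L .\qedhere
\]
\end{proof}

\begin{lem}[No short circles]
\label{lem:circles}
For a sequence of graph cones with the lower sign, and for large $n$, the space $L_n$ contains no isometrically embedded circle of length less than $2\pi$.
\end{lem}
\begin{proof}
For $k=2$ this follows from Lemma~\ref{lem:angle}. Let $k\ge3$, and suppose that along a subsequence there are such circles, of lengths $\lambda_n<2\pi$. Choose six equally spaced points $y_j$, $j\in\mathbb{Z}/6$, on each; we suppress the index $n$. Put
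\[
 \alpha_j=\dist(y_j,y_{j+1})=(1+O(t_n))\frac{\lambda_n}6,\qquad
 \beta_j=\dist(y_{j-1},y_{j+1})=(1+O(t_n))\frac{\lambda_n}3 ,
\]
and $e_j=\alpha_{j-1}+\alpha_j-\beta_j$. Let $\theta_j\in[0,\pi]$ be the exterior angles of the round hexagon with these vertices. By the spherical law of cosines,
\[
 \sin\alpha_{j-1}\sin\alpha_j\,(1-\cos\theta_j)=\cos\beta_j-\cos(\alpha_{j-1}+\alpha_j)\le(\alpha_{j-1}+\alpha_j)e_j .
\]
Hence $\theta_j^2=O(e_j/\lambda_n)$.

Since $e_j=O(t_n\lambda_n)$, the angles tend to zero. The first inequality of Lemma~\ref{lem:polygon} then gives $\lambda_n\to2\pi$. Along a further subsequence, the hexagons converge to a great circle $\Gamma$ divided into six equal arcs $\Gamma_j$. Lemma~\ref{lem:distance} now gives the sharper estimates
\[
 \alpha_j=\frac{\lambda_n}6-t_nI(\Gamma_j)+o(t_n),\qquad
 \beta_j=\frac{\lambda_n}3-t_n\big(I(\Gamma_{j-1})+I(\Gamma_j)\big)+o(t_n).
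\]
So $e_j=o(t_n)$, and therefore $\theta_j^2=o(t_n)$. By the second inequality of Lemma~\ref{lem:polygon}, $\sum\alpha_j\ge2\pi-o(t_n)$. Thus
\[
 \lambda_n=\sum_j\alpha_j+t_nI(\Gamma)+o(t_n)\ge2\pi+t_nI(\Gamma)-o(t_n),
\]
which by~\eqref{eq:area} exceeds $2\pi$ for large $n$. This is a contradiction.
\end{proof}

\subsection{Edge lengths}

Assume $\cosec>\kappa$ or $\cosec<\kappa$. By Lemma~\ref{lem:decomposition} there are metrics $A_i$ with
\begin{equation}
\label{eq:gauss}
 R=\kappa\,g\wedge g\pm\sum_{i=1}^qA_i\wedge A_i .
\end{equation}
Take $T$ and $\varphi_i$ from Theorem~\ref{thm:common}. For an edge $[a,b]$, let $\rho_i$ be the distance from $a$ to $b$ in the metric $A_i$, and define
\begin{equation}
\label{eq:edges}
 \ell(a,b)^2=d(a,b)^2\pm\sum_i\Big[\big(\varphi_i(a)-\varphi_i(b)\big)^2-\big(\varphi_i(a)+\varphi_i(b)\big)\rho_i^2-\tfrac1{12}\rho_i^4\Big].
\end{equation}
To motivate this, suppose $M$ were a Euclidean submanifold with second fundamental forms $A_i$. With the upper sign, \eqref{eq:edges} would be the squared chord length, to fourth order, after moving each vertex by $\varphi_i$ along the $i$th normal. The formula makes sense without such an embedding, and the following identity takes the place of the Gauss equation.

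\begin{lem}[Chord identity]
\label{lem:identity}
Let $A$ be a symmetric form on $\R^m$, also regarded as a matrix, and let $\varphi$ be any function. Put $f(a)=\frac12A(a,a)+\varphi(a)$ and $\xi(a)=-\big(\varphi(a)+\frac16A(a,a)\big)Aa$. Then, with $\rho^2=A(a-b,a-b)$,
\begin{multline*}
 (\varphi(a)-\varphi(b))^2-(\varphi(a)+\varphi(b))\rho^2-\tfrac1{12}\rho^4-\tfrac13(A\wedge A)(a,b)\\
 =(f(a)-f(b))^2+2\langle\xi(a)-\xi(b),a-b\rangle .
\end{multline*}
\end{lem}
\begin{proof}
With $\alpha=A(a,a)$, $\beta=A(b,b)$ and $\gamma=A(a,b)$, both sides expand to
\[
 (\varphi(a)-\varphi(b))^2-(\varphi(a)+\varphi(b))(\alpha+\beta-2\gamma)-\frac{\alpha^2+\beta^2}{12}-\frac{\alpha\beta}2+\frac{\gamma(\alpha+\beta)}3.\qedhere
\]
\end{proof}

Consider a convergent blow-up and an edge $[a,b]$ of $T_\infty$. Write $a_n,b_n$ for the corresponding vertices of $T_n$, in the rescaled coordinates. Let $\xi_i$ be given by Lemma~\ref{lem:identity} for $A_i(x)$ and $\hat\varphi_i$, and put
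\[
 \tilde a_n=a_n\pm t_n\sum_i\xi_i(a).
\]
By~\eqref{eq:expansion}, $d(a_n,b_n)^2/t_n=|a_n-b_n|^2-\frac{t_n}3R(a,b)+o(t_n)$. The bracket in~\eqref{eq:edges}, divided by $t_n^2$, converges to the same expression in $\hat\varphi_i$ and $A_i(x)$. Substituting~\eqref{eq:gauss} and applying Lemma~\ref{lem:identity}, we obtain
\begin{equation}
\label{eq:key}
 \frac{\ell(a_n,b_n)^2}{t_n}=|\tilde a_n-\tilde b_n|^2-\frac{\kappa t_n}3|a\wedge b|^2\pm t_n\sum_i\big(f_i(a)-f_i(b)\big)^2+o(t_n).
\end{equation}
No rate of convergence of $a_n$ to $a$ is needed here, because the leading term retains the actual positions.

\begin{lem}[Small distortion]
\label{lem:distortion}
Let $\epsilon>0$. For sufficiently fine $h$, the lengths~\eqref{eq:edges} make $T$ into a $\kappa$-polyhedral manifold $X$, and $\Phi:X\to M$ is $(1+\epsilon)$-bi-Lipschitz.
\end{lem}
\begin{proof}
In a convergent blow-up, the lengths $\ell/\sqrt{t_n}$ on a simplex converge to those of a nondegenerate Euclidean simplex of $T_\infty$, and the rescaled curvature $\kappa t_n$ tends to zero. The Gram matrix at a vertex, computed from the law of cosines in curvature $\kappa t_n$, is therefore positive definite for large $n$. So the model simplex exists.

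Parametrise it by barycentric coordinates, using radial projection in the quadric model if $\kappa\neq0$. This is compatible with passing to faces. In these coordinates its rescaled metric converges uniformly to that of the limit simplex. By Lemma~\ref{lem:stable}, so does $\Phi_n^*g/t_n$. Lemma~\ref{lem:principle} shows that, for sufficiently fine $h$, all the model simplices exist and $d\Phi$ is $(1+\epsilon)$-bi-Lipschitz on each. Since $\Phi$ is a locally bi-Lipschitz homeomorphism, the same bound holds for lengths of curves, and hence for distances.
\end{proof}

\begin{lem}[Links come from graph cones]
\label{lem:links}
Consider a convergent blow-up in which $x_n$ is the vertex of $T_n$ corresponding to a vertex $o=0$ of $T_\infty$. If $\tau\ni o$ is a simplex of codimension $k\ge2$, then its links in the polyhedral metrics are the unit spheres of a sequence of graph cones in $\R^k$.
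\end{lem}
\begin{proof}
Rescale the polyhedral metric by $1/t_n$. In a model simplex containing $o$, let $e_a$ be the tangent vector at $o$ that exponentiates to the vertex $a$, so that $e_o=0$. Then $|e_a\wedge e_b|\to|a\wedge b|$, and \eqref{eq:expansion} in the model space gives
\[
 \frac{\ell(a_n,b_n)^2}{t_n}=|e_a-e_b|^2-\frac{\kappa t_n}3|a\wedge b|^2+o(t_n).
\]
Comparing with~\eqref{eq:key}, we find for all vertices $a,b$ of the simplex that
\begin{equation}
\label{eq:tangent}
 |e_a-e_b|^2=|\tilde a_n-\tilde b_n|^2\pm t_n\sum_i\big(f_i(a)-f_i(b)\big)^2+o(t_n).
\end{equation}

The vectors $\tilde a_n-\tilde o_n$ converge to $a$. For large $n$ they therefore span a complete simplicial fan isomorphic to the fan of $T_\infty$ at $o$. Let $f_{i,n}$ be linear on its cones, with $f_{i,n}(\tilde a_n-\tilde o_n)=f_i(a)-f_i(o)$. The linear pieces of $f_{i,n}$ converge to those of $f_i-f_i(o)$. By Theorem~\ref{thm:common}, $f_{i,n}$ is strictly convex for large $n$.

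Identify $e_a$ with $\tilde a_n-\tilde o_n$. A quadratic form is determined linearly by its values on the edges of a nondegenerate simplex, and our simplices converge to a nondegenerate one. So \eqref{eq:tangent} says that the tangent cone at $o$ has the metric
\[
 G_n=|\cdot|^2\pm t_n\sum_i(df_{i,n})^2+o(t_n).
\]

Let $W_n$ be the span of the cone corresponding to $\tau$, and let $W_n^\perp$ be its orthogonal complement for the standard metric. The cones containing $\tau$ project to a complete simplicial fan in $W_n^\perp$. The link of $\tau$ is the unit sphere of this fan in the quotient metric. On each cone this metric is
\[
 v\mapsto\min_{w\in W_n}G_n(v+w,v+w)=G_n(v,v)+O(t_n^2)|v|^2,
\]
because $G_n(v,w)=O(t_n)|v||w|$. The linear pieces of $f_{i,n}$ on the cones containing $\tau$ agree on $W_n$. Their restrictions to $W_n^\perp$ form a strictly convex function on the projected fan.

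Identify the spaces $W_n^\perp$ with $\R^k$ by a convergent sequence of isometries. The restricted functions converge to a function that is strictly convex on a complete simplicial fan. It is the support function of a polytope with this normal fan. The polytope has nonempty interior, since the cones contain no lines. All conditions of Definition~\ref{de:cones} are met.
\end{proof}

\subsection{Global approximation}

We can now prove Petrunin's conjecture.

\begin{thm}[Polyhedral approximation]
\label{thm:main}
Let $M$ be a complete Riemannian manifold of dimension $m\ge2$, and let $\kappa\in\R$.
\begin{enumerate}
\item If $\cosec>\kappa$, then $M$ is a Lipschitz limit of $\kappa$-polyhedral $m$-manifolds of curvature at least $\kappa$.
\item If $\cosec<\kappa$, then $M$ is a Lipschitz limit of $\kappa$-polyhedral $m$-manifolds that are locally $\mathrm{CAT}(\kappa)$.
\end{enumerate}
\end{thm}
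\begin{proof}
Given $\epsilon>0$, take $X$ from Lemma~\ref{lem:distortion}. It is complete, since $M$ is. Consider the following assertion about a point of $M$: if it is a vertex, then every simplex containing it satisfies the hypothesis of (L) in the first case, or of (U) in the second.

Take a blow-up in which the $x_n$ are vertices. By Lemma~\ref{lem:stable}, after passing to a subsequence it is convergent and the $x_n$ correspond to one vertex of $T_\infty$. Only finitely many simplices contain this vertex. Those of codimension less than two impose no condition, and Lemma~\ref{lem:links} applies to the others. In the first case, Lemma~\ref{lem:angle} shows that the total angles are less than $2\pi$ for large $n$. In the second case, Lemma~\ref{lem:circles} shows that the links contain no short circles for large $n$. By Lemma~\ref{lem:principle}, the assertion holds at every point when $h$ is sufficiently fine. Now apply (L) or (U).
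\end{proof}

\begin{cor}[Non-strict bounds]
\label{cor:nonstrict}
If $\cosec\ge\kappa$, then for every $\epsilon>0$ the manifold $M$ is a Lipschitz limit of polyhedral manifolds of curvature at least $\kappa-\epsilon$. If also $\kappa\neq0$, then it is a Lipschitz limit of $\kappa$-polyhedral manifolds of curvature at least $\kappa$. The analogous statements hold for upper bounds.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\kappa'=\kappa\mp\epsilon$. If $\kappa\ne0$, multiply distances by $\sqrt{\kappa'/\kappa}$ and let $\epsilon\to0$.
\end{proof}

For upper bounds the restriction $\kappa\neq0$ cannot be removed. A closed irreducible quotient of $\mathbb{H}^2\times\mathbb{H}^2$ has $\cosec\le0$, but Davis, Okun and Zheng~\cite{DOZ99} proved that it has no nonpositively curved piecewise Euclidean metric.

\begin{cor}[Complex projective space]
For every $r\ge1$ and $\epsilon>0$, the Fubini--Study metric on $\CP^r$ is a Lipschitz limit of polyhedral metrics of curvature at least $-\epsilon$.
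\end{cor}
\begin{proof}
The average of $(\alpha\wedge J\alpha)^2$ over unit covectors $\alpha$ lies in $\cone$. It is a $U(r)$-invariant K\"ahler curvature tensor with positive holomorphic sectional curvature, hence a positive multiple of the Fubini--Study tensor. So $\cosec\ge0$, and Corollary~\ref{cor:nonstrict} applies.
\end{proof}

\begin{cor}[Pinched negative curvature]
A complete Riemannian $m$-manifold with $-1-2/m^2\le\sec\le-1$ is a Lipschitz limit of locally $\mathrm{CAT}(0)$ piecewise Euclidean manifolds. It also carries a complete, locally $\mathrm{CAT}(-1)$, piecewise hyperbolic metric.
\end{cor}
\begin{proof}
We have $-m^2R=(m^2+1)\,g\wedge g+E$, where $E$ has sectional curvatures in $[-1,1]$. Lemma~\ref{lem:pinching} gives $\cosec\le-2/m$. Apply Theorem~\ref{thm:main} with $\kappa=0$ for the first statement. For the second, apply it with $\kappa=-1/m$ and rescale.
\end{proof}

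\section{Conclusions}

A strict bound on cosectional curvature is sufficient for global polyhedral approximation, whatever the topology of the manifold. Joint protection supplies a single triangulation on which every term of the curvature tensor is represented by a strictly convex function. The areas determined by these functions give the angle defects to first order, and they also control the lengths of closed geodesics in the links.

Two questions remain outside the reach of this argument. The first is the borderline case $\cosec\ge0$ with no loss in the bound. In particular, we do not decide whether the Fubini--Study metric on $\CP^2$ is a limit of nonnegatively curved Euclidean polyhedra~\cite{Pet25}. The second is the best pinching constant. We have not tried to optimise $1+2/m^2$, and much weaker pinching might suffice if the polyhedral metric is not required to be close to the given one.

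\end{document}
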